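\documentclass[reqno]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\allowdisplaybreaks[2]
\title{Optimal Oriented Ramsey Numbers for Digraphs with a Given Number of Arcs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05C55, 05C20, 05D10}
\keywords{Ramsey theory, tournaments, acyclic digraphs, ordered graphs, dependent random choice.}

\newtheorem{tha}{Theorem}
\renewcommand{\thetha}{\Alph{tha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{sett}[thm]{Setup}
\numberwithin{equation}{section}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\rd}{{\rm r}}
\newcommand{\bl}{{\rm b}}

\begin{document}
\begin{abstract}
We prove that an acyclic digraph with $m$ arcs and no isolated vertices is contained in every tournament on $2^{O(\sqrt m)}$ vertices. This is the directed form of a conjecture of Erd\H{o}s which Sudakov proved for ordinary graphs. The bound is best possible up to the constant, and it removes a factor $(\log\log m)^{3/2}$ from the exponent obtained by Brada\v{c}, Morawski, Sudakov and Wigderson. For ordered graphs, our method replaces that factor by $20^{\log^* m}$.
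\end{abstract}
\maketitle

\section{Introduction}
A {\bf tournament} is an orientation of a complete graph. A digraph is {\bf acyclic} if it has no directed cycle. The {\bf oriented Ramsey number} $\vec r(H)$ of an acyclic digraph $H$ is the least $N$ such that every tournament on $N$ vertices contains a copy of $H$. Its study began with transitive tournaments.

\begin{tha}[Stearns (1959) \cite{St}, Erd\H{o}s--Moser (1964) \cite{EM}]\label{thA}
The transitive tournament $T_k$ on $k$ vertices satisfies $2^{(k-1)/2}\le \vec r(T_k)\le 2^{k-1}$.
\end{tha}

Thus $\log \vec r(T_k)$ has the order of the square root of the number of arcs. The same is true for the two-color Ramsey number $r(K_k)$, and Erd\H{o}s \cite{E} conjectured that no graph does essentially worse than a clique with as many edges. After Alon, Krivelevich and Sudakov \cite{AKS} had come within a factor $\log m$ in the exponent, the conjecture was confirmed.

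\begin{tha}[Sudakov (2011) \cite{Su}]\label{thB}
Every graph $H$ with $m$ edges and no isolated vertices satisfies $r(H)\le 2^{O(\sqrt m)}$.
\end{tha}

Dragani\'c and Sudakov \cite{DS} have just extended Theorem \ref{thB} to any fixed number of colors. For digraphs the problem has remained open, as it has for ordered graphs. An {\bf ordered graph} is a graph with a linear order on its vertices. Its {\bf ordered Ramsey number} $r_<(H)$ is the least $N$ such that every red/blue coloring of the pairs of $\{1,\dots,N\}$ contains a monochromatic copy of $H$ in the given order \cite{BCKK,CFLS}. To our knowledge, the best bounds so far are the following.

\begin{tha}[Brada\v{c}--Morawski--Sudakov--Wigderson (2024) \cite{BMSW}]\label{thC}
If $H$ is an acyclic digraph, or an ordered graph, with $m$ edges and no isolated vertices, then $\vec r(H)$, respectively $r_<(H)$, is at most $2^{O(\sqrt m(\log\log m)^{3/2})}$.
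\end{tha}

We settle the problem for digraphs, in a counting form.

\begin{thm}[Main Theorem]\label{main}
There is an absolute constant $C$ with the following property. Let $H$ be an acyclic digraph with $m\ge1$ arcs and $n$ vertices, none of them isolated. Then every tournament on $N\ge 2^{C\sqrt m}$ vertices contains at least $(2^{-C\sqrt m}N)^n$ labeled copies of $H$. In particular, $\vec r(H)\le 2^{O(\sqrt m)}$.
\end{thm}

Together with Theorem \ref{thA}, this shows that the largest oriented Ramsey number of such a digraph is $2^{\Theta(\sqrt m)}$. Our proof gives $C=2^{43}$; we have not tried to make it small.

For ordered graphs we do not reach $2^{O(\sqrt m)}$, and that question stays open. However, the loss in Theorem \ref{thC} can be made smaller than any fixed iterate of the logarithm. Let $\log^* m$ be the number of times that $\log_2$ must be applied to $m$ to obtain a number at most $1$.

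\begin{thm}\label{ordered}
Every ordered graph $H$ with $m\ge1$ edges and no isolated vertices satisfies
$$\log_2 r_<(H)\le 1000\cdot 20^{\log^* m}\sqrt m .$$
\end{thm}

The proofs in \cite{Su,DS} place the vertices of large degree on a clique and the rest of the graph in its common neighborhood. In a digraph, the vertices of small degree need many different patterns of in- and out-neighbors in that clique, so there is no single neighborhood to work in. Nor can one rely only on an abundance of cliques, as in \cite{DS}: an oriented graph with many copies of $T_k$ need not contain a directed path on $k+1$ vertices. Indeed, Fox, He and Wigderson \cite{FHW} showed that even acyclic digraphs of bounded degree can have superlinear oriented Ramsey numbers.

Our argument has a parallel in Ishigami's proof \cite{I} that bounded-degree hypergraphs have linear Ramsey numbers. Its induction hypothesis is a lower bound on the number of ways to extend an embedding by one vertex. This is what allows exceptional partial embeddings to be discarded, level by level, with a separate error parameter for each level. Our scheme is similar but uses no regularity lemma. Our levels are ranges of degrees, and we express the abundance of extensions by a game in which an opponent forbids vertices before every move.

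The game lets us embed the vertices of large degree by induction while protecting large lists of candidates for the other vertices. If this fails, we obtain two sets with almost all arcs between them in one direction. One set may be tiny, but the other is large. We put a short segment of $H$ into the tiny set and continue in the large one. In this way the cost of the induction hypothesis is paid once, however many segments there are, and the additional costs of the levels form a convergent series.

Several ingredients are not ours. The division of the vertices by degree comes from \cite{AKS}, and the use of rounds with summable costs from \cite{Su}. The alternative between a greedy embedding and a sparse pair is due to Graham, R\"odl and Ruci\'nski \cite{GRR}; it was applied to ordered graphs and tournaments in \cite{CFLS,FHW,BMSW}. Lemma \ref{ext} below is a version of dependent random choice in the style of Fox and Sudakov \cite{FS}. All proofs are given in full.

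\section{Statements of Extension Lemma and Main Lemma}
\begin{sett}
Logarithms are to base $2$. Digraphs have no loops or multiple arcs. The {\bf neighbors} of a vertex are its in- and out-neighbors, and its {\bf degree} is their number. We write $H[U]$ for the subdigraph induced by $U$. An {\bf embedding} is an injection which maps arcs to arcs. Parameters are real numbers unless we call them integers.
\end{sett}

\begin{df}[Embedding game]
Let $H$ be a digraph, let $S$ be a set of vertices of a tournament, and let $w\ge1$. In the {\bf game $(H,S,w)$}, Embedder builds a map $\varphi:V(H)\to S$ one vertex at a time. In each move she names a vertex $v$ which is not yet embedded. Opponent then forbids at most $w$ vertices for this move, and Embedder chooses an image $\varphi(v)\in S$ which is not forbidden. She wins if she completes an embedding of $H$.

A number $Q\ge1$ is {\bf admissible} for $H$ if Embedder has a winning strategy in every game $(H,S,w)$ with $w\ge1$ and $|S|\ge Qw$.
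\end{df}

A number larger than an admissible one is admissible. We will often use the following observation. If Embedder wins $(H,S,w+w')$, then she wins $(H,S,w)$ even while avoiding, in each move, up to $w'$ further vertices of her own choice.

\begin{lemma}\label{base}
The number $4^n$ is admissible for every acyclic digraph on $n$ vertices.
\end{lemma}

The next lemma concerns a relation $\Gamma\subset A\times B$. A {\bf common neighbor} of a sequence in $A$ is an element of $B$ related to all its terms, and vice versa.

\begin{lemma}[Extension Lemma]\label{ext}
Let $A,B$ be non-empty finite sets, and let $\Gamma\subset A\times B$ satisfy $|\Gamma|\ge(1-\varepsilon)|A||B|$, where $0<\varepsilon\le1/2$. Let $Q\ge1$, let $0\le q\le p$ and $\kappa\ge1$ be integers, and put
$$\sigma=\frac{2^{-2\varepsilon\kappa(p+1)}}{4Q}.$$
Then there are a set $A'\subset A$ with $|A'|\ge 2Q\sigma|A|$ and a family of sequences in $A'$, called {\bf safe}, such that
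\begin{enumerate}
\item[(i)] the empty sequence is safe;
\item[(ii)] every safe sequence of length less than $q$ has fewer than $\sigma|A|$ extensions by one term of $A'$ which are not safe;
\item[(iii)] every safe sequence of length $q$ has at least $\sigma^{1/\kappa}|B|$ common neighbors.
\end{enumerate}
\end{lemma}

Theorem \ref{main} will follow by iterating the next statement.

\begin{lemma}[Main Lemma]\label{ml}
Let $H$ be an acyclic digraph on $n\ge1$ vertices. Let $P_1,\dots,P_M$ be a partition of $V(H)$ into possibly empty {\bf blocks}, with no arc from $P_j$ to $P_i$ for $i<j$. Let $D>0$ and $0<\rho\le1/4$. Call a vertex {\bf heavy} if its degree in $H$ exceeds $D$, and {\bf light} otherwise.

Suppose that $Q_0$ is admissible for $H[U]$ for every set $U$ of heavy vertices, and that $Q_1$ is admissible for $H[P_i]$ for every $i$. Then
\begin{equation}\label{Q}
Q=48\,n\,Q_0\,Q_1^2\,\rho^{-(M+1)D}\,2^{8\rho M(n+1)}
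\end{equation}
is admissible for $H$.
\end{lemma}

It is essential that $Q_0$ appears in (\ref{Q}) to the first power, and that the exponent of $Q_1$ does not depend on $M$.

\section{Proof of Main Lemma}
We first prove the two auxiliary lemmas.

\begin{proof}[Proof of Lemma \ref{base}]
We use induction on $n$, the case $n=0$ being trivial. Let $|S|\ge4^nw$. If $k$ vertices have out-degree less than $|S|/4$ in $S$, then counting the arcs among them gives $k<|S|/2+1$. Hence more than $|S|/2-1\ge 2w-1\ge w$ vertices have out-degree at least $|S|/4\ge 4^{n-1}w$. Embedder maps a source of the digraph to one of these which is not forbidden. She then continues by induction in its out-neighborhood.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ext}]
Put $s=\kappa(p+1)$ and $\eta=2Q\sigma=2^{-2\varepsilon s}/2$. Choose $s$ elements of $B$ independently and uniformly at random, and let $A'$ be the set of their common neighbors. By convexity, and since $1-\varepsilon\ge2^{-2\varepsilon}$ for $\varepsilon\le 1/2$,
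$$\Ex|A'|\ge(1-\varepsilon)^s|A|\ge2\eta|A|.$$
Call a sequence in $A^q$ {\bf bad} if it has fewer than $\sigma^{1/\kappa}|B|$ common neighbors, and let $Y$ count the bad sequences with all terms in $A'$. A given bad sequence is counted with probability at most $\sigma^{s/\kappa}=\sigma^{p+1}\le\sigma^{q+1}$. Thus
$$\Ex\left[\frac{|A'|}{|A|}-\frac{Y}{(\sigma|A|)^q}\right]\ge2\eta-\sigma\ge\eta .$$
Fix an outcome for which the expression in brackets is at least $\eta$. Then $|A'|\ge\eta|A|$ and $Y<(\sigma|A|)^q$.

Call a sequence of length $\ell\le q$ in $A'$ safe if it is an initial segment of fewer than $(\sigma|A|)^{q-\ell}$ bad sequences in $(A')^q$. Then (i) holds, and (iii) holds because a safe sequence of length $q$ is not bad. A sequence of length $\ell<q$ with at least $\sigma|A|$ unsafe extensions is an initial segment of at least $\sigma|A|\cdot(\sigma|A|)^{q-\ell-1}$ bad sequences, so it is not safe. This proves (ii).
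\end{proof}

We turn to Lemma \ref{ml}. Fix $w\ge1$ and a tournament. Put
$$\sigma=\frac{2^{-4\rho M(n+1)}}{4Q_1},\qquad t=\frac w\sigma\ge4w,\qquad
N_k=3nQ_0t\rho^{-D}\bigl(\sigma^{1/M}\rho^{D}\bigr)^{-k}.$$
Note that $N_0\le N_1\le\dots\le N_M=Qw$. It therefore suffices to prove the following for $k=0,1,\dots,M$.
\begin{equation}\label{star}
\begin{minipage}{0.84\textwidth}
If $F$ is induced in $H$ by $k$ consecutive blocks and $|S|\ge N_k$, then Embedder wins $(F,S,w)$.
\end{minipage}
\end{equation}
We use induction on $k$. For $k=0$ there is nothing to embed, so let $k\ge1$ and fix $F$ and $S$.

\begin{df}[Holes]
A {\bf hole} is a pair $(A,B)$ of subsets of $S$, not necessarily disjoint, with
$$|A|\ge t,\qquad |B|\ge\rho^{D-1}|S|,$$
such that either every vertex of $A$ has fewer than $\rho|B|$ in-neighbors in $B$, or every vertex of $A$ has fewer than $\rho|B|$ out-neighbors in $B$.
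\end{df}

\begin{claim}[Case of no hole]
If there is no hole, then Embedder wins $(F,S,w)$.
\end{claim}
\begin{proof}
For each light vertex $v$ of $F$ which is not yet embedded, let the {\bf list} $L(v)$ be the set of $x\in S$ such that $\varphi(u)\to x$ for all embedded in-neighbors $u$ of $v$, and $x\to\varphi(u)$ for all embedded out-neighbors $u$ of $v$. Embedder will maintain
\begin{equation}\label{list}
|L(v)|\ge\rho^{\ell}|S|,
\end{equation}
where $\ell$ is the number of embedded neighbors of $v$. This holds at the start.

Suppose that $u$ is about to be embedded, and let $v$ be a light neighbor of $u$ which is not yet embedded. At most $D-1$ neighbors of $v$ are embedded, so $|L(v)|\ge\rho^{D-1}|S|$. Let $Z(v)$ be the set of $x\in S$ for which the choice $\varphi(u)=x$ would leave fewer than $\rho|L(v)|$ vertices in $L(v)$. Since $(Z(v),L(v))$ is not a hole, $|Z(v)|<t$. Hence Embedder keeps (\ref{list}) by avoiding at most $nt$ vertices in this move.

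She first embeds the heavy vertices of $F$. We have $|S|\ge N_0\ge Q_0(w+nt)$. By the assumption on $Q_0$, she can do this while avoiding both Opponent's vertices and the sets $Z(v)$.

She then embeds the light vertices in any order, each into its list. By (\ref{list}), the list has at least $\rho^D|S|\ge3nt$ elements. At most $w+nt+n<3nt$ of them are forbidden, lie in some $Z(v)$, or are already used. So a valid choice always exists.
\end{proof}

\begin{claim}[Case of a hole]
If there is a hole, then Embedder wins $(F,S,w)$.
\end{claim}
\begin{proof}
Let $(A,B)$ be a hole. Suppose first that every vertex of $A$ has fewer than $\rho|B|$ in-neighbors in $B$. Since $\rho|B|\ge\rho^D|S|\ge1$, every vertex of $A$ has at least $|B|-1-\rho|B|\ge(1-2\rho)|B|$ out-neighbors in $B$.

Let $P$ be the first of the $k$ blocks of $F$. Apply Lemma \ref{ext} to the set $\Gamma$ of arcs from $A$ to $B$, with
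$$\varepsilon=2\rho,\quad \kappa=M,\quad p=n,\quad q=|P|,$$
and with $Q_1$ as the parameter $Q$. The number $\sigma$ of that lemma is our $\sigma$. We obtain a set $A'$ with $|A'|\ge Q_1\cdot2\sigma|A|$, where $\sigma|A|\ge\sigma t=w$. So Embedder wins $(H[P],A',2\sigma|A|)$.

By (i) and (ii), she can therefore embed $H[P]$ in $A'$ against an opponent who forbids $w$ vertices, while keeping the sequence of her choices safe. By (iii), the set $B'$ of common out-neighbors of $\varphi(P)$ in $B$ then satisfies
$$|B'|\ge\sigma^{1/M}|B|\ge\sigma^{1/M}\rho^D|S|\ge N_{k-1}.$$
By the induction hypothesis she can go on to embed the other $k-1$ blocks in $B'$. The set $B'$ is disjoint from $\varphi(P)$, and all arcs of $F$ between $P$ and the other blocks are directed away from $P$. So the result is an embedding of $F$.

If instead every vertex of $A$ has fewer than $\rho|B|$ out-neighbors in $B$, she argues in the same way with the last block of $F$ and with common in-neighbors.
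\end{proof}

The two claims prove (\ref{star}), and with it Lemma \ref{ml}. \qed

\section{Proof of the Main Theorem}
For a positive integer $m$, let $\mathcal H_m$ be the class of acyclic digraphs with at most $m$ arcs and at most $m$ vertices. Put $K=2^{42}$.

\begin{prop}\label{adm}
The number $2^{K\sqrt m}$ is admissible for every member of $\mathcal H_m$.
\end{prop}
\begin{proof}
We use induction on $m$. Fix $m$, assume the statement for all smaller positive integers, and write $d=\sqrt m$. Define
$$c_{10}=2^{41},\qquad c_j=c_{j-1}+5K2^{-j/2}\quad(j\ge11).$$
Since $5\sum_{j\ge11}2^{-j/2}<1/2$, we have $c_j<K$ for all $j$. So it is enough to show, by induction on $j\ge10$, that $2^{c_jd}$ is admissible for every $H\in\mathcal H_m$ with $n\le16^jd$ vertices. For $j=10$ this follows from Lemma \ref{base}.

Let $j\ge11$. We may assume that $n>16^{j-1}d$. Since $n\le d^2$, this gives $d>16^{j-1}$. We apply Lemma \ref{ml} with
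$$M=2^j,\qquad D=2\cdot16^{1-j}d,\qquad \rho=16^{-2j}.$$
There are at most $2m/D=16^{j-1}d$ heavy vertices. By the induction on $j$, we may take $Q_0=2^{c_{j-1}d}$.

To define the blocks, order $V(H)$ so that all arcs go forward, and give each vertex the weight $1+(\text{its in-degree})$. The total weight is at most $2m$. Put a vertex into $P_i$ if the total weight up to and including it lies in the interval $\bigl(2m(i-1)/M,\,2mi/M\bigr]$. In each block, the vertices other than the first have total weight less than $2m/M$, and every arc inside the block ends at one of them. So each block spans at most $2m/M$ arcs and has at most $2m/M+1$ vertices.

As $3<M\le m$, each $H[P_i]$ lies in $\mathcal H_{m'}$ with $m'=\lfloor3m/M\rfloor$, and $1\le m'<m$. By the induction on $m$, we may take $Q_1=2^{K\sqrt{3m/M}}$.

The remaining factors in (\ref{Q}) are estimated as follows, using $d>16^{j-1}\ge2^{40}$ in the second line:
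\begin{align*}
2\log Q_1&\le 4K2^{-j/2}d,\\
\log(48n)&\le6+2\log d\le\sqrt d\le4^{1-j}d,\\
(M+1)D\log(1/\rho)&\le2^{j+1}\cdot32\cdot16^{-j}d\cdot8j=512\,j\,8^{-j}d,\\
8\rho M(n+1)&\le16\cdot8^{-j}d.
\end{align*}
For $j\ge11$ the last three bounds add up to less than $2^{-j/2}d$. Hence the admissible number $Q$ given by Lemma \ref{ml} satisfies
$$\log Q\le c_{j-1}d+(4K+1)2^{-j/2}d\le c_jd. \qedhere$$
\end{proof}

Now let $H$ be as in Theorem \ref{main}. It has at most $2m$ vertices, so $H\in\mathcal H_{2m}$. By Proposition \ref{adm}, the number $2^{C\sqrt m}$ is admissible for $H$ with $C=2^{43}$. Let $S$ be the vertex set of a tournament on $N\ge2^{C\sqrt m}$ vertices, and put $w=2^{-C\sqrt m}N\ge1$. Then Embedder wins $(H,S,w)$.

Call a partial embedding {\bf winning} if Embedder can win from it. For a winning partial embedding which is not complete, consider the vertex that she names next. More than $w$ of its possible images give a winning partial embedding, since otherwise Opponent could forbid them all. By induction on $\ell$, a winning partial embedding with $\ell$ vertices left has at least $w^\ell$ completions. So $H$ has at least $w^n$ embeddings, which proves Theorem \ref{main}. \qed

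\section{Proof of the Theorem for Ordered Graphs}
In an ordered graph, the list of a light vertex must lie between the images of the heavy vertices around it. We therefore extend the game so that Embedder also reserves room for vertices which she does not embed yet. For subsets $A,B$ of a linearly ordered set, $A<B$ means that every element of $A$ precedes every element of $B$.

\begin{df}[Ordered game]
A {\bf marked graph} is an ordered graph $F$ in which each vertex is either {\bf active} or {\bf passive}. Let $e(F)$, $v(F)$ and $a(F)$ be its numbers of edges, vertices and active vertices. Let $S$ be a linearly ordered set whose pairs are colored red and blue, and let $w\ge1$.

In the {\bf red game $(F,S,w)$}, Embedder treats each vertex $v$ once, in an order of her choice. If $v$ is active, she names it, Opponent forbids at most $w$ vertices, and she chooses $\varphi(v)\in S$ which is not forbidden; we put $L_v=\{\varphi(v)\}$. If $v$ is passive, she announces a set $L_v\subset S$ with $|L_v|\ge w$. She wins if
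\begin{enumerate}
\item[(G1)] $L_u<L_v$ whenever $u$ precedes $v$ in $F$, and
\item[(G2)] all pairs between $\varphi(u)$ and $L_v$ are red whenever $uv$ is an edge, $u$ is active, and $u$ was treated before $v$.
\end{enumerate}
The {\bf blue game} is defined likewise. A number $Q$ is {\bf admissible} for a pair $(F_\rd,F_\bl)$ of marked graphs if, whenever $w\ge1$ and $|S|\ge Qw$, Embedder wins the red game $(F_\rd,S,w)$ or the blue game $(F_\bl,S,w)$.
\end{df}

A won game remains won if $S$ is enlarged or $w$ is decreased. If all vertices are active, a win produces a monochromatic ordered copy. The next lemma is the argument of Erd\H{o}s and Szekeres \cite{ES}.

\begin{lemma}\label{es}
Let $0<\theta<1$, $\nu=v(F_\rd)+v(F_\bl)$ and $\Pi=\theta^{-a(F_\rd)}(1-\theta)^{-a(F_\bl)}$. Then $3\nu\Pi$ is admissible for $(F_\rd,F_\bl)$.
\end{lemma}
\begin{proof}
We use induction on $\nu$, and we may assume that neither graph is empty. Let $|S|\ge3\nu\Pi w$. Let $S_0$ consist of the first $\lfloor2w\rfloor+1\le3w$ elements of $S$, and put $Y=S\setminus S_0$. Then $|Y|\ge3(\nu-1)\Pi w$.

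Suppose that the first vertex $u$ of one of the graphs, say $F_\rd$, is passive. By induction, Embedder wins in $Y$ the blue game on $F_\bl$ or the red game on $F_\rd-u$. In the latter case she wins the red game on $F_\rd$ by first announcing $L_u=S_0$.

Suppose now that both first vertices are active. Each $x\in S_0$ has at least $\theta|Y|$ red neighbors or at least $(1-\theta)|Y|$ blue neighbors in $Y$. One alternative holds for more than $w$ vertices $x$; by symmetry let it be the first. Let $u$ be the first vertex of $F_\rd$. For each such $x$, the induction hypothesis for $(F_\rd-u,F_\bl)$ applies to the red neighborhood of $x$ in $Y$. If it gives a blue win for some $x$, we are done. Otherwise Embedder wins the red game by first mapping $u$ to such an $x$ which is not forbidden.
\end{proof}

\begin{lemma}[Ordered form of Main Lemma]\label{oml}
Let $F_\rd,F_\bl$ be marked graphs, each with at most $n$ vertices and at most $p$ active vertices, where $n\ge1$ and $p$ is an integer. Let $D'>0$ and $0<\rho\le1/2$. For $c\in\{\rd,\bl\}$, let $F'_c$ be obtained from $F_c$ by making all vertices of degree at most $D'$ passive. Split $F_c$ into an initial segment $F_c^1$ and the remaining segment $F_c^2$.

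Suppose that $Q_0\ge1$ is admissible for $(F'_\rd,F'_\bl)$, and that $Q_1\ge1$ is admissible for $(F_\rd^i,F_\bl)$ and $(F_\rd,F_\bl^i)$ for $i=1,2$. Put $\sigma=2^{-40\rho(p+1)}/(4Q_1)$. Then
$$Q=2nQ_0\rho^{-D'}\sigma^{-21/20}$$
is admissible for $(F_\rd,F_\bl)$.
\end{lemma}
\begin{proof}
Let $|S|\ge Qw$. Put $t=w\sigma^{-21/20}\ge4w$ and $w'=2nt\rho^{-D'}$, so that $|S|\ge Q_0w'$. By symmetry we may assume that Embedder wins the red game $(F'_\rd,S,w')$. A {\bf hole} is now a pair of sets $A<B$ in $S$, both of size at least $t$, with fewer than $\rho|A||B|$ red pairs between them.

{\bf Case of no hole.} Call a vertex {\bf postponed} if it is active in $F_\rd$ but passive in $F'_\rd$. Embedder follows her strategy for $(F'_\rd,S,w')$. When it announces $L_v$ for a postponed vertex $v$, she only records the list $K_v=L_v$. From then on, each time she embeds a neighbor $u$ of $v$, she replaces $K_v$ by the red neighborhood of $\varphi(u)$ in $K_v$.

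She ensures that each replacement keeps at least a $\rho$-fraction of $K_v$. As $v$ has degree at most $D'$, we then always have $|K_v|\ge\rho^{D'}w'=2nt$. By (G1), the image of $u$ lies entirely on a prescribed side of $K_v$. Since there is no hole, fewer than $t$ vertices on that side have fewer than $\rho|K_v|$ red neighbors in $K_v$. So she has to avoid at most $w+nt\le w'$ vertices in each move, which her strategy allows.

Afterwards she embeds the postponed vertices one by one into their lists, updating the remaining lists by the same rule. This is possible because $2nt>w+nt$.

We check that she has won the red game $(F_\rd,S,w)$. Condition (G1) is inherited from the simulated game. So is (G2), except for the edges $uv$ where $v$ is postponed and $u$ was embedded after $K_v$ was recorded. For these edges (G2) holds by the updating rule. Note that a postponed vertex is treated before postponed vertices only, so no other condition arises.

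{\bf Case of a hole $(A,B)$.} We may assume that Embedder does not win the red game $(F_\rd,S,w)$. Then she wins no red game on $F_\rd$ in a subset of $S$ with a parameter at least $w$.

Apply Lemma \ref{ext} to the blue pairs in $A\times B$, with $\varepsilon=\rho$, $\kappa=20$, $q=a(F_\bl^1)$, and with $Q_1$ as the parameter $Q$. We obtain $A'$ with $|A'|\ge Q_1\cdot2\sigma|A|$, where $\sigma|A|\ge w$. So Embedder wins the blue game $(F_\bl^1,A',2\sigma|A|)$. She plays it against an opponent who forbids $w$ vertices, keeping the sequence of images of active vertices safe. The set $B'$ of common blue neighbors of these images in $B$ has size at least
$$\sigma^{1/20}t=w/\sigma\ge Q_1w .$$
So she can next win the blue game $(F_\bl^2,B',w)$. The two plays together satisfy (G1) and (G2), and she wins the blue game $(F_\bl,S,w)$.
\end{proof}

For a marked graph $F$ and $D\ge1$, write $\|F\|_D=e(F)+v(F)+Da(F)$. Define
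$$\alpha_0=100,\qquad\alpha_j=2^{\alpha_{j-1}},\qquad C_j=410\cdot20^j .$$

\begin{prop}\label{oadm}
Let $j\ge0$ be an integer and let $D,m_\rd,m_\bl\ge1$. Suppose that $\|F_\rd\|_D\le m_\rd$, that $\|F_\bl\|_D\le m_\bl$, and that $d=(m_\rd m_\bl)^{1/4}$ is at most $\alpha_jD$. Then $2^{C_jd}$ is admissible for $(F_\rd,F_\bl)$.
\end{prop}
\begin{proof}
We use induction on $j$ and, for fixed $j$, on $\lfloor m_\rd+m_\bl\rfloor$. Let $\mu$ and $\mu R$ be the smaller and the larger of $m_\rd,m_\bl$, and put $\alpha=d/D$. Then
\begin{equation}\label{rel}
d=\mu^{1/2}R^{1/4}\ge R^{1/4},\qquad \mu/D=\alpha dR^{-1/2},
\end{equation}
and each graph has at most $\mu R\le d^4$ vertices.

Suppose first that $\alpha\le100R^{1/4}$, which covers the case $j=0$. Apply Lemma \ref{es} with $\theta=m_\rd/(m_\rd+m_\bl)$. We have $\log(3\nu)\le\log(6d^4)\le7d$. Since $a(F_c)\le m_c/D$,
$$\log\Pi\le\frac\mu D\Bigl(R\log\bigl(1+\tfrac1R\bigr)+\log(1+R)\Bigr)\le100\,dR^{-1/4}(3+\log R)\le400d .$$
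So $2^{C_0d}$ is admissible.

Suppose now that $\alpha>100R^{1/4}$, so that $j\ge1$. By the induction on $j$ we may assume that $\alpha>\alpha_{j-1}$. By (\ref{rel}) we have $\mu>100D$. We choose the data for Lemma \ref{oml}.

Give each vertex of $F_c$ a weight equal to $1$ plus its number of earlier neighbors, plus $D$ if it is active. The total weight is $\|F_c\|_D$. Let $F_c^1$ be the longest initial segment of weight at most $m_c/2$. The vertices of $F_c^2$ other than its first have total weight at most $m_c/2$. Hence, for $i=1,2$,
$$\|F_c^i\|_D\le m_c/2+1+D\le0.52\,m_c .$$
Replacing $m_c$ by $0.52\,m_c\ge1$ lowers $m_\rd+m_\bl$ by more than $1$, and it multiplies $d$ by less than $0.85$. By the inner induction we may take $Q_1=2^{0.85C_jd}$.

Put $D'=\sqrt3\,d/\alpha_{j-1}$, which exceeds $D$. At most $2m_c/D'$ vertices of $F_c$ have degree greater than $D'$, so $\|F'_c\|_{D'}\le3m_c$. Also $(9m_\rd m_\bl)^{1/4}=\alpha_{j-1}D'$. By the induction on $j$ we may take $Q_0=2^{\sqrt3C_{j-1}d}$.

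Finally take $n=d^4$, $p=\lfloor\mu R/D\rfloor$ and $\rho=\alpha_j^{-3}$. By (\ref{rel}) we have $p+1\le2\alpha dR^{1/2}\le2\alpha^3d/10^4$, and so $40\rho(p+1)\le d$. Therefore
$$\log(2n)\le5d,\qquad D'\log(1/\rho)=3\sqrt3\,d\le6d,\qquad\log(1/\sigma)\le3d+0.85C_jd .$$
The admissible number $Q$ given by Lemma \ref{oml} thus satisfies
$$\log Q\le(15+1.74C_{j-1}+0.9C_j)\,d\le C_jd. \qedhere$$
\end{proof}

Let $H$ be as in Theorem \ref{ordered}, with all vertices active. Then $\|H\|_1\le5m$. For $j=\log^*m$ we have $\alpha_j\ge3m\ge\sqrt{5m}$. Apply Proposition \ref{oadm} with $F_\rd=F_\bl=H$, $D=1$ and $m_\rd=m_\bl=5m$, and take $w=1$. We obtain
$$r_<(H)\le\bigl\lceil2^{C_j\sqrt{5m}}\bigr\rceil\le2^{1000\cdot20^j\sqrt m},$$
which proves Theorem \ref{ordered}. \qed

\medskip
The loss in Theorem \ref{ordered} has one source. In Lemma \ref{oml} both sides of a hole may be tiny, so the factor $Q_0$ is paid again each time a graph is halved. In Lemma \ref{ml} one side is large and $Q_0$ is paid only once.

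\end{document}
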